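\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fW}{\mathfrak W}

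\title{Irreducibility of moduli spaces on surfaces with $K\cdot H<0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that all nonempty moduli spaces of semistable torsion-free sheaves on a
polarized complex surface $(X,H)$ with $K_X\cdot H<0$ are irreducible. This
extends theorems of Walter and Yoshioka, and it also holds for modules over
orders. We also prove irreducibility for Bridgeland moduli spaces on all del
Pezzo surfaces. Both results come from a general criterion, which deduces the
irreducibility of a moduli stack from the vanishing of higher Ext groups. The
class need not be primitive, and the stability condition need not be generic.
\end{abstract}

\section*{Introduction}
Let $X$ be a smooth complex projective surface with an ample divisor $H$. The
Gieseker semistable sheaves with a given Chern character $v$ of positive rank
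have a projective moduli space $M_H(v)$. In general this space can be
nonreduced, reducible, or disconnected. One would like conditions on $(X,H)$
that exclude such behavior for all $v$ at once:
\begin{enumerate}
\item When are all stacks of semistable sheaves smooth?
\item When are they all irreducible?
\end{enumerate}

For the first question, Serre duality gives the classical sufficient condition
$K_X\cdot H<0$. The known answers to the second one need more. Irreducibility
holds on $\mathbf P^2$ by \cite{DLP} and \cite{HiL}. Walter \cite{Wa} proved it
on a birationally ruled surface with fiber class $f$ when $(K_X+f)\cdot H<0$.
His condition already fails for the anticanonical polarization of a del Pezzo
surface of degree $1$ or $2$. G\'omez \cite{Go} treated rank two on del Pezzo
surfaces with a generic polarization. Recently Yoshioka \cite{Yo} showed that
$K_X\cdot H<0$ is enough on geometrically ruled surfaces. In the other
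direction, Coskun and Huizenga \cite{CH} found disconnected moduli spaces on
rational surfaces with $K_X\cdot H>0$. We show that $K_X\cdot H<0$ is enough on
every surface. In fact the sheaves do not have to be semistable.

\begin{theorem}[Theorem \ref{thm:sheaves}, Corollary \ref{cor:sheaves}]
\label{intro:sheaves}
Assume $K_X\cdot H<0$, and let $v$ be a Chern character of positive rank.
\begin{enumerate}
\item Let $I\subset\mathbb R$ be a half-open interval of length $-K_X\cdot H$.
The stack of torsion-free sheaves of class $v$ whose Harder--Narasimhan slopes
lie in $I$ is smooth and irreducible, or empty.
\item The same holds for the stack of $\mu_H$-semistable sheaves of class $v$.
The space $M_H(v)$ is a normal irreducible variety, or empty.
\end{enumerate}
\end{theorem}

The statements about stacks become false for a closed interval, and for
$K_X\cdot H=0$; see Section \ref{sec:sharp}. We prove the theorem for modules
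over maximal orders of global dimension two, which covers del Pezzo orders and
log del Pezzo orbifolds. There is also a version for nef classes $H$. For $H=f$
it concerns the sheaves that are balanced on the general fiber, which is the case
at the heart of \cite{Wa}.

The two questions can also be asked for the stacks $\fM_\sigma(v)$ of Bridgeland
semistable objects. On $\mathbf P^2$, Li and Zhao proved smoothness and
irreducibility for generic $\sigma$, first for the classes of Hilbert schemes
\cite{LZ1} and then for primitive classes \cite{LZ2}. In \cite{LZ3} they proved
smoothness for certain moduli spaces on Poisson surfaces. Our second result
concerns the divisorial stability conditions $\sigma_{\beta,\omega}$, which are
recalled in Section \ref{sec:reviewstab}.

\begin{theorem}[Theorem \ref{thm:bridgeland}]\label{intro:bridgeland}
Let $\sigma=\sigma_{\beta,\omega}$, and let $v$ be a class with
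$\im Z_\sigma(v)>0$. The stack $\fM_\sigma(v)$ is smooth and irreducible, or
empty, in each of the following cases:
\begin{enumerate}
\item $X$ is a del Pezzo surface;
\item $-K_X$ is nef and numerically nonzero, $\sigma$ is generic for $v$, and
$(\rk v,K_X\cdot c_1(v))\neq(0,0)$.
\end{enumerate}
\end{theorem}

In the first case $\sigma$ may lie on a wall. Hence the spaces of stable objects
on the two sides of such a wall are birational whenever both are nonempty.

Both theorems rest on the following criterion, which is not specific to surfaces.
We call a stack of objects \emph{complete} if it has a proper good moduli space
and admits a positive linear function such as the rank; see Definition
\ref{def:complete}.

\begin{theorem}[Theorem \ref{thm:criterion}]\label{intro:criterion}
Let $\fM(v)$ be a nonempty complete stack of objects of class $v$. If
$\Ext^i(E,F)=0$ for all $E,F\in\fM(v)$ and all $i\geq2$, then $\fM(v)$ is
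irreducible.
\end{theorem}

When every object is stable, this is essentially known. It follows from an
argument of Mukai \cite{Mu}, in the form given by Kaledin, Lehn and Sorger
\cite[Theorem 4.1]{KLS}; see also \cite{ES} and \cite{Mar}. That argument writes
a point of the moduli space as a degeneracy locus, using the fact that a nonzero
morphism between two of the objects is an isomorphism. This fact fails for
strictly semistable objects.

We work on the stack instead. To a connected component $\fM$ and an object $F$ we
attach Euler characteristics $e_k(F)$, which count semi-invariant functions on
the stack of morphisms $B\to F$ with $B\in\fM$. They depend only on the class of
$F$. On the other hand, a morphism is GIT semistable exactly when it is
injective. So for large $k$ the numbers $e_k(F)$ only see the subobjects of $F$
that lie in $\fM$. The same comparison applies to the first Harder--Narasimhan
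factor of an unstable sheaf, and this gives Theorem \ref{intro:sheaves}.

Several ingredients have earlier sources. The principle that unstable points do
not contribute to Euler characteristics at large level is familiar from
\cite{TW} and \cite{HaL}; we need only an elementary case, which we prove.
Numerical criteria for the existence of subobjects go back to Schofield's work on
quivers \cite{Sch}. For Bridgeland stable objects we obtain the vanishing of
$\Ext^2$ as in \cite{LZ1}, by intersecting a wall with its translate under
$\otimes K_X$. We combine this with moving in small steps, as is done for Fano
threefolds in \cite{KM}.

\section{Background Material}
\subsection{Review: Families and Good Moduli Spaces}
We work over $\mathbb C$. Let $X$ be a projective variety, and let $\cA$ be a
coherent $\cO_X$-algebra whose stalks have finite global dimension. Write $\cD$
for the bounded derived category of coherent left $\cA$-modules. For Theorems
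\ref{intro:sheaves} and \ref{intro:bridgeland} one may take $X$ smooth and
$\cA=\cO_X$ throughout.

A \emph{family} over $S$ is a perfect complex of $\cA\boxtimes\cO_S$-modules. For
two families $\mathcal E$ and $\mathcal F$, the relative complex
$\RHom_S(\mathcal E,\mathcal F)$ is perfect on $S$, and its formation commutes
with base change. Let $N(\cA)$ be the quotient of $K_0(\cD)\otimes\mathbb Q$
obtained by identifying the fibers of every family over a smooth connected curve.
The \emph{class} $[E]$ of an object is its image in $N(\cA)$. The Euler form
$\chi(E,F)=\sum(-1)^i\dim\Ext^i(E,F)$ depends only on the classes. On a smooth
surface, the Chern character identifies $N(\cO_X)$ with
$\mathbb Q\oplus\NS(X)_{\mathbb Q}\oplus\mathbb Q$.

Let $\cP$ be a full subcategory of the heart of a bounded t-structure on $\cD$,
closed under kernels, cokernels and extensions. For $0\ne v\in N(\cA)$, let
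$\fM(v)$ be the stack of families whose fibers lie in $\cP$ and have class $v$.

\begin{definition}\label{def:complete}
The stack $\fM(v)$ is \emph{complete} if the following conditions hold.
\begin{enumerate}
\item It is an algebraic stack of finite type with affine diagonal, and it has a
proper good moduli space.
\item There is $T\in\cD$ such that $\chi(T,B)>0$ for every nonzero $B$ that is a
subquotient in $\cP$ of an object of $\fM(v)$.
\end{enumerate}
It is \emph{hereditary} if $\Ext^i(E,F)=0$ for all $E,F\in\fM(v)$ and $i\geq2$.
\end{definition}

Obstructions to deforming $E$ lie in $\Ext^2(E,E)$. So a complete hereditary
stack is smooth of dimension $-\chi(v,v)$. We will use the following facts.

\begin{proposition}\label{prop:recall}
Let $\fM$ be an algebraic stack of finite type with affine diagonal and with a
good moduli space $\pi:\fM\to M$.
\begin{enumerate}
\item \emph{(\cite[Theorem 4.16]{Al})} The functor $\pi_*$ is exact and preserves
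coherence. The map $\pi$ is surjective and closed, with connected fibers. If
$\fM$ is normal, so is $M$.
\item \emph{(\cite[Theorem 4.12]{AHR})} The space $M$ is covered by \'etale maps
$U\to M$, with $U$ affine, such that $\fM\times_MU\simeq[W/G]$ for an affine
scheme $W$ and a reductive group $G$.
\item \emph{(\cite[Theorem 1.4]{Ke})} Let a reductive group $G$ act on an affine
scheme of finite type. If the closure of an orbit $Gz$ meets a closed invariant
subset, then $\lim_{t\to0}\lambda(t)z$ exists and lies in that subset for some
one-parameter subgroup $\lambda$.
\end{enumerate}
\end{proposition}

We call a map $U\to M$ as in 2 a \emph{chart}. Every open subspace of $M$ is
covered by finitely many charts.

\subsection{Review: Sheaves on Surfaces and Orders}\label{sec:revieworders}
By a \emph{regular order on a surface} we mean a pair $(X,\cA)$, where $X$ is a
normal projective surface and $\cA$ is a maximal order in a central simple
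$\mathbb C(X)$-algebra, with stalks of global dimension at most two. Its
canonical divisor is
\[
K=K_X+\sum_D(1-1/e_D)D,
\]
where $e_D$ is the ramification index of $\cA$ along the prime divisor $D$. The
main example is a smooth surface with $\cA=\cO_X$ and $K=K_X$. The rank, first
Chern class and Hilbert polynomial of a module are those of the underlying
$\cO_X$-module.

The bimodule $\omega_\cA=\mathcal Hom(\cA,\omega_X)$ is invertible, and Serre
duality reads
\begin{equation}\label{eq:serre}
\Ext^i(E,F)^*\simeq\Ext^{2-i}(F,\omega_\cA\otimes_\cA E);
\end{equation}
see \cite{SV} and \cite{CK}. For torsion-free $E$ we have
\begin{equation}\label{eq:c1}
c_1(\omega_\cA\otimes_\cA E)=c_1(E)+\rk(E)K.
\end{equation}
Indeed, at the generic point of $D$ we have
$\omega_\cA=\omega_X\otimes J^{1-e_D}$, where $J$ is the radical, and each
quotient $J^iE/J^{i+1}E$ has length $\rk(E)/e_D$.

For a real Cartier class $H$ put $\mu_H(E)=H\cdot c_1(E)/\rk E$. If $E$ is
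torsion-free, let $\mu^+_H(E)$ be the supremum of the slopes of its nonzero
submodules. Let $\mu^-_H(E)$ be the infimum of the slopes of its nonzero
torsion-free quotients. We say that $E$ \emph{has slopes in} an interval $I$ if
$\mu_H^\pm(E)\in I$.

Now let $H$ be an ample Cartier divisor. The torsion-free modules of class $v$
with slopes in $I$ form an open substack $\fW_I(v)$ of the stack of coherent
modules. Every torsion-free module has a Harder--Narasimhan (HN) filtration for
Gieseker stability. It refines the filtration for slope stability. In a flat
family over a variety, the HN filtrations form a flat family over a dense open
set. For these facts see \cite[Sections 1.3 and 2.3]{HL}; the proofs apply to
modules, using the Quot scheme of $\cA$-linear quotients.

Let $\cP(p)$ consist of zero and the Gieseker semistable modules with reduced
Hilbert polynomial $p$. It is closed under kernels, cokernels and extensions.
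Simpson \cite[Theorems 1.21 and 4.7]{Si} constructs a projective moduli space of
such modules, with fixed Hilbert polynomial, as a good quotient of an open subset
of a Quot scheme. Therefore the stacks $\fM(v)$ attached to $\cP(p)$ are
complete, with $T=\cA(-mH)$ for $m\gg0$. We write $M_H(v)$ for the good moduli
space.

\subsection{Review: Divisorial Stability Conditions}\label{sec:reviewstab}
Let $X$ be a smooth projective surface and $\cA=\cO_X$. For
$\beta,\omega\in\NS(X)_{\mathbb R}$ with $\omega$ ample, there is a stability
condition $\sigma_{\beta,\omega}$ in the sense of \cite{Br}, with central charge
\[
Z_{\beta,\omega}(E)=-\ch_2^\beta(E)+\frac{\omega^2}2\rk E
+i\,\omega\cdot\ch_1^\beta(E),\qquad \ch^\beta=e^{-\beta}\ch .
\]
Its heart is the tilt of the category of coherent sheaves at the slope
$\mu_\omega=\omega\cdot\beta$. It has the support property and depends
continuously on $(\beta,\omega)$; see \cite{AB} and \cite[Theorem 6.10]{MS}. In
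particular, the stability of a fixed object is an open condition on
$(\beta,\omega)$. Tensoring by $\cO(D)$ carries $\sigma_{\beta,\omega}$ to
$\sigma_{\beta+D,\omega}$.

Write $\cP_\sigma$ for the slicing of $\sigma=\sigma_{\beta,\omega}$. If
$Z_\sigma(v)$ has phase $\phi\in(0,1)$, let $\fM_\sigma(v)$ be the stack attached
to $\cP_\sigma(\phi)$. It is algebraic of finite type with affine diagonal, and
it has a proper good moduli space, by \cite[Theorem 7.25]{AHH} and
\cite[Theorems 1.3 and 21.24]{BLM}.

By the support property, the stable factors of the objects of $\fM_\sigma(v)$
have only finitely many classes. A rational linear form close to $\im Z_\sigma$
is positive on all of them. As the Euler form is nondegenerate, a positive
multiple of this form is $\chi(T,-)$ for some $T$. Hence $\fM_\sigma(v)$ is
complete. We call $\sigma$ \emph{generic for $v$} if the classes of all these
stable factors are proportional to $v$.

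\section{Vanishing of Ext$^2$}
\subsection{Intervals of Slopes}
\begin{lemma}\label{lem:window}
Let $(X,\cA)$ be a regular order on a surface, and let $H$ be ample with
$K\cdot H<0$. Let $I$ be a half-open interval of length $-K\cdot H$. If $E$ and
$F$ are torsion-free with slopes in $I$, then $\Ext^i(E,F)=0$ for $i\geq2$.
\end{lemma}
\begin{proof}
By (\ref{eq:c1}) we have
$\mu^+_H(\omega_\cA\otimes E)=\mu_H^+(E)+K\cdot H<\mu_H^-(F)$. So
$\Hom(F,\omega_\cA\otimes E)=0$, and we apply (\ref{eq:serre}).
\end{proof}

\subsection{Moving Along a Wall}
In this subsection $X$ is a smooth surface. For a pair $\ell=(\alpha,\rho)$ with
$\alpha\in\NS(X)_{\mathbb R}$ and $\rho>0$, put
\[
f_\ell(E)=\ch_2(E)+\alpha\cdot c_1(E)+\frac{\alpha^2-\rho^2}{2}\rk E .
\]
The \emph{wall} $\Sigma_\ell$ is the set of stability conditions
$\sigma_{-\alpha-xh,\,th}$, where $h$ is a real ample class with $h^2=1$, and
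where $x^2+t^2=\rho^2$ and $t>0$. It is a union of semicircles, one for each $h$,
and it is connected. At such a point define $\phi\in(0,1)$ by
$e^{i\pi\phi}=(-x+it)/\rho$. Writing $e^\alpha\ch(E)=(r,c,s)$, we find
\[
\re Z(E)=-s-x\,h\cdot c+\frac{t^2-x^2}2r,\qquad \im Z(E)=t(h\cdot c+xr).
\]
Therefore
\begin{equation}\label{eq:wall}
\im\big(e^{-i\pi\phi}Z(E)\big)=\frac t\rho\Big(s-\frac{\rho^2}2r\Big)
=\frac t\rho\,f_\ell(E).
\end{equation}
Every pair $(\sigma_{\beta,\omega},\phi)$ with $\phi\in(0,1)$ arises in this way:
take $t=\sqrt{\omega^2}$, $h=\omega/t$, $x=-t\cot\pi\phi$ and
$\alpha=-\beta-xh$.

For fixed $h$, the next lemma is the familiar constancy of stability along a
semicircular wall, as in \cite{Mac}. We also need to vary $h$.

\begin{lemma}\label{lem:constant}
The subcategories $\cP_\sigma(>\phi)$, $\cP_\sigma(\geq\phi)$ and
$\cP_\sigma(\phi)$ do not depend on the point $\sigma\in\Sigma_\ell$.
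\end{lemma}
\begin{proof}
It suffices to compare two nearby points. Rotate each stability condition so that
its phase $\phi$ becomes $0$. We get $(Z,\cP)$ and $(Z',\cP')$ whose slicings are
at distance less than $\frac14$. By (\ref{eq:wall}), $\im Z'$ is a positive
multiple of $\im Z$.

Let $0\neq E\in\cP(\psi)$ with $\psi\geq0$. Let $E'\to E\to R$ be the triangle in
which $R$ is the last HN factor of $E$ for $\cP'$, of phase $\psi'$. Suppose
$\psi'\leq0$. Then $\psi<\frac14$ and $\psi'>-\frac14$, so
$E'[1]\in\cP(>\frac12)$. Since $R$ is an extension of $E'[1]$ by $E$, it lies in
$\cP(\geq\psi)$. It also lies in $\cP(<\frac14)$. Hence $\im Z(R)\geq0$, with
strict inequality if $\psi>0$. But $\im Z'(R)\leq0$, with strict inequality if
$\psi'<0$. So $\psi=\psi'=0$.

This proves $\cP(>0)\subset\cP'(>0)$ and $\cP(\geq0)\subset\cP'(\geq0)$. By
symmetry these are equalities. Finally, $\cP(0)$ is the intersection of
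$\cP(\geq0)$ with the right orthogonal of $\cP(>0)$.
\end{proof}

We denote the three subcategories by $\cD_\ell^>$, $\cD_\ell^\geq$ and
$\cP_\ell$. The stable objects are the simple objects of $\cP_\ell$, so they do
not depend on $\sigma$ either.

\begin{lemma}\label{lem:compare}
Let $\ell=(\alpha,\rho)$ and $\ell'=(\alpha+\delta,\rho')$, where $\delta$ is
ample and $(\rho-\rho')^2<\delta^2$. Then $\cD^\geq_\ell\subset\cD^>_{\ell'}$. In
particular $\Hom(F,E[i])=0$ for $F\in\cP_\ell$, $E\in\cP_{\ell'}$ and $i\leq0$.
\end{lemma}
\begin{proof}
Write $\delta=bh$ with $h^2=1$ and $b>0$. The hypothesis is preserved when we
subdivide the segment from $\ell$ to $\ell'$, and the conclusion is transitive.
So we may assume $|\rho-\rho'|<b<\rho+\rho'$. Then the circles $x^2+t^2=\rho^2$
and $(x-b)^2+t^2=\rho'^2$ meet at a point with $t>0$. The stability condition
$\sigma=\sigma_{-\alpha-xh,\,th}$ lies on both walls. The two phases satisfy
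\[
-\cot\pi\phi=\frac xt>\frac{x-b}t=-\cot\pi\phi'.
\]
Thus $\phi>\phi'$, and $\cP_\sigma(\geq\phi)\subset\cP_\sigma(>\phi')$.
\end{proof}

\begin{proposition}\label{prop:ext2}
Assume that $-K_X$ is nef and numerically nonzero. Let $E,F\in\cP_\ell$, where
$F$ is stable and $(\rk F,K_X\cdot c_1(F))\neq(0,0)$. Then $\Ext^i(E,F)=0$ for
$i\geq2$.
\end{proposition}
\begin{proof}
Put $D=-K_X$. Then $E\otimes K_X\in\cP_{\ell'}$ for $\ell'=(\alpha+D,\rho)$. Fix
an ample class $h$ with $h^2=1$. By the Hodge index theorem, $D\cdot h>0$.

For small $\epsilon\geq0$ we choose
$\ell_\epsilon=(\alpha_\epsilon,\rho_\epsilon)$ with
\[
\alpha_\epsilon=\alpha-\epsilon h+\epsilon mD,\qquad
\rho_\epsilon=\rho+O(\epsilon),\qquad f_{\ell_\epsilon}(F)=0,
\]
where $m$ is a constant. If $\rk F\neq0$, take $m=0$ and solve for
$\rho_\epsilon$. If $\rk F=0$, take $\rho_\epsilon=\rho$ and
$m=h\cdot c_1(F)/D\cdot c_1(F)$.

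For $\epsilon=0$, the object $F$ is stable of phase $\frac12$ for
$\sigma_{-\alpha_\epsilon,\,\rho_\epsilon h}$. It remains stable for small
$\epsilon$, and its phase remains $\frac12$ by (\ref{eq:wall}). Hence
$F\in\cP_{\ell_\epsilon}$.

For small $\epsilon>0$ the class
$\delta=\alpha+D-\alpha_\epsilon=(1-\epsilon m)D+\epsilon h$ is ample, and
\[
\delta^2\geq2\epsilon(1-\epsilon m)D\cdot h>(\rho-\rho_\epsilon)^2 .
\]
Lemma \ref{lem:compare} gives $\Hom(F,E\otimes K_X[j])=0$ for $j\leq0$. Now apply
Serre duality.
\end{proof}

\section{Irreducibility via GIT}
In Sections \ref{sec:invariant} to \ref{sec:criterion} we fix a complete
hereditary stack $\fM(v)$ and a connected component $\fM$ of it. By Proposition
\ref{prop:recall}, $\fM$ has a proper good moduli space $\pi:\fM\to M$. So every
perfect complex $P$ on $\fM$ has a finite Euler characteristic
$\chi(\fM,P)=\chi(M,\pi_*P)$.

\subsection{An Invariant of the Class}\label{sec:invariant}
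Let $\cB$ be the universal family over $\fM$. With $T$ as in Definition
\ref{def:complete}, put
\[
L=\det\RHom_\fM(T,\cB),\qquad d=\chi(T,v)>0 .
\]
For $F\in\cD$ and $k\geq0$ define
\[
C_F=\RHom_\fM(\cB,F),\qquad
e_k(F)=\chi\big(\fM,\ \Sym^{kd}(C_F^\vee)\otimes L^{-k}\big).
\]
Here $\Sym^n$ is the derived symmetric power, that is, the $S_n$-invariant
summand of the $n$-th derived tensor power.

\begin{lemma}\label{lem:class}
The number $e_k(F)$ depends only on the class $[F]\in N(\cA)$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the quotient of the ring
$K_0(\mathrm{Perf}\,\fM)\otimes\mathbb Q$ by the ideal of all $y$ such that
$\chi(\fM,yy')=0$ for every $y'$. The function $\chi(\fM,-)$ descends to
$\Lambda$. It is enough to show that
\[
s(F)=\sum_{n\geq0}[\Sym^nC_F^\vee]\,q^n\ \in\ 1+q\Lambda[[q]]
\]
depends only on $[F]$. Clearly $s(F\oplus F')=s(F)s(F')$.

Let $\mathcal F$ be a family over a smooth connected curve $S$, and let $P$ be
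perfect on $\fM$. The complex $\Sym^n(C_{\mathcal F}^\vee)\otimes P$ is perfect
on $\fM\times S$. Its direct image on $S$ is bounded and coherent, since
$(\pi\times\mathrm{id})_*$ is exact and preserves coherence, and $M$ is proper.
The derived fiber of this direct image at $u\in S$ computes the cohomology of
$\Sym^n(C_{\mathcal F_u}^\vee)\otimes P$. Thus $s(\mathcal F_u)$ is independent
of $u$.

Given a triangle $F'\to F\to F''$, scaling the connecting morphism gives a family
over $\mathbb A^1$ that joins $F$ to $F'\oplus F''$. So $s$ is a homomorphism on
$K_0(\cD)$, and it is constant in families. The group $1+q\Lambda[[q]]$ is a
$\mathbb Q$-vector space, by the logarithm. Hence $s$ factors through $N(\cA)$.
\end{proof}

\subsection{Semistable Morphisms}
We now compute $e_k(F)$ for an object $F=A'\oplus Q'$ such that $A'\in\cP$ and,
for all $B\in\fM$,
\begin{equation}\label{eq:F}
\Ext^i(B,A')=0\ \text{ for }i\geq2,\qquad \Ext^i(B,Q')=0\ \text{ for }i\neq1 .
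\end{equation}
Then $C_F$ has Tor amplitude in $[0,1]$, and $\Hom(B,F)=\Hom(B,A')$.

Let $U\to M$ be a chart, with $\fM\times_MU=[W/G]$. The scheme $W$ is smooth and
affine, and $G$ is reductive. So $C_F$ is represented over $U$ by a complex
$V^0\to V^1$ of equivariant vector bundles on $W$. Let $Y$ be the total space of
$V^0$. The differential is a section of the pullback of $V^1$ to $Y$. Let
$Z\subset Y$ be its zero scheme. The stack $[Z/G]$ parametrizes points $B$ of
$\fM\times_MU$ together with a morphism $\varphi:B\to F$. Moreover,
$\bigoplus_n\Sym^nC_F^\vee$ is the Koszul complex of the section. We write $H_j$
for its homology in degree $j$. These are equivariant coherent sheaves on $Z$.
Only finitely many are nonzero, and $H_0=\cO_Z$.

Call $z\in Z$ \emph{semistable} if, for some $k>0$, some $G$-invariant section of
$L^{-k}$ on $Z$ is nonzero at $z$. Such points form an open set $Z^{ss}$. The
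next lemma is a computation of the same kind as King's \cite{Ki}.

\begin{lemma}\label{lem:git}
A closed point $z=(B,\varphi)$ of $Z$ is semistable if and only if
$\varphi:B\to A'$ is injective.
\end{lemma}
\begin{proof}
Let $\Theta=[\Spec\mathbb C[t]/\mathbb G_m]$, where $t$ has degree $-1$. We first
recall the Rees description of maps $\Theta\to\fM$ that send $1$ to $B$. Such a
map is a graded family $\bigoplus_wB_w$ over $\mathbb C[t]$. It has maps
$t:B_{w+1}\to B_w$, with $B_w=0$ for $w\gg0$ and $B_w=B$ for $w\ll0$. Its fiber
at $0$ is the sum of the cones $\mathrm{gr}_w$ of these maps. As $\cP$ is closed
under summands and extensions, all $\mathrm{gr}_w$ and all $B_w$ lie in $\cP$. So
the $B_w$ form a filtration of $B$ in $\cP$. Conversely, each such filtration
defines a map $\Theta\to\fM$.

The constant family $F\otimes\mathbb C[t]$ is $F$ in degrees $w\leq0$ and zero in
degrees $w>0$. Hence $\varphi$ extends over $\Theta$ if and only if it vanishes
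on $B_1$. In that case we get a map $\Theta\to[Z/G]$ through $z$, because the
composite $\Theta\to M$ is constant. The pullback of $L$ to $\Theta$ is a free
graded $\mathbb C[t]$-module with a generator $g$ of degree
\[
m=\sum_w w\,\chi(T,\mathrm{gr}_w).
\]
Sections over $\Theta$ are the elements of degree zero.

Suppose $\ker\varphi\neq0$. Take $B_w=B$ for $w\leq0$, $B_1=\ker\varphi$, and
$B_2=0$. Then $\varphi$ extends, and $m=\chi(T,\ker\varphi)>0$. For $k>0$ and
$j\geq0$, the element $t^jg^{-k}$ has degree $-j-km<0$. So $L^{-k}$ has no
nonzero section over $\Theta$, and $z$ is not semistable.

Conversely, suppose that $z$ is not semistable. Let
$\widehat Z=\Spec_Z\bigoplus_{k\geq0}L^{-k}$ be the total space of $L$, and let
$\hat z$ be a nonzero vector over $z$. Every invariant function on $\widehat Z$
that vanishes on the zero section also vanishes at $\hat z$. Invariant functions
separate disjoint closed invariant subsets, so the closure of $G\hat z$ meets the
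zero section. Part 3 of Proposition \ref{prop:recall} now gives a map
$\Theta\to[Z/G]$ through $z$, together with a nonzero section of $L$ over
$\Theta$ that vanishes at $0$. This section is a scalar multiple of $t^mg$, so
$m>0$. Hence $\mathrm{gr}_w\neq0$ for some $w>0$. Then
$0\neq B_1\subset\ker\varphi$.
\end{proof}

Let $\cH_{j,k}$ be the homology sheaf in degree $j$ of
$\pi_*(\Sym^{kd}(C_F^\vee)\otimes L^{-k})$. It is coherent on $M$, and
\begin{equation}\label{eq:ek}
e_k(F)=\sum_{j\geq0}(-1)^j\chi(M,\cH_{j,k}).
\end{equation}

\begin{lemma}\label{lem:local}
We have $\cH_{j,k}(U)=H^0(Z,H_j\otimes L^{-k})^G$. If $H_j$ vanishes on $Z^{ss}$,
then this group is zero for $k\gg0$.
\end{lemma}
\begin{proof}
The scalar automorphisms of $B$ act with weight $1$ on $C_F^\vee$ and with weight
$d$ on $L$. So they act on $\Sym^n(C_F^\vee)\otimes L^{-k}$ with weight $n-kd$,
and $\pi_*$ kills this complex unless $n=kd$. We may therefore replace
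$\Sym^{kd}C_F^\vee$ by the whole Koszul complex. As taking $G$-invariants is
exact, the formula follows.

Since $G$ is reductive, the ring $R=\bigoplus_{k\geq0}H^0(Z,L^{-k})^G$ is
finitely generated, and $\bigoplus_{k\geq0}\cH_{j,k}(U)$ is a finite graded
$R$-module. Suppose that $H_j$ vanishes on $Z^{ss}$. Then every element of $R$ of
positive degree vanishes on the support of $H_j$, so it acts nilpotently. A power
of the ideal $R_{>0}$ therefore kills the module, which must be zero in large
degrees.
\end{proof}

\subsection{The Criterion}\label{sec:criterion}
\begin{proposition}\label{prop:key}
Let $A\in\fM$, and let $Q\in\cD$ satisfy $\Ext^i(B,Q)=0$ for all $B\in\fM$ and
all $i$. Let $A'\in\cP$ and $Q'\in\cD$ satisfy (\ref{eq:F}). If
\[
[A]+[Q]=[A']+[Q'],
\]
then some object of the component $\fM$ is a subobject of $A'$.
\end{proposition}
\begin{proof}
Suppose not. Apply the construction above to $F=A'\oplus Q'$, on each member of a
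finite cover of $M$ by charts. By Lemma \ref{lem:git}, $Z^{ss}$ is always empty.
Lemma \ref{lem:local} and (\ref{eq:ek}) give $e_k(A'\oplus Q')=0$ for $k\gg0$.
Since $C_Q=0$, Lemma \ref{lem:class} shows that
\[
e_k(A)=e_k(A\oplus Q)=0\qquad\text{for }k\gg0 .
\]

Now apply the construction to $F=A$. This is allowed because $\fM(v)$ is
hereditary. An injection $B\to A$ with $B\in\fM$ is an isomorphism, since
$\chi(T,-)$ vanishes on its cokernel. So every semistable pair $(B,\varphi)$ is
isomorphic to $(A,\mathrm{id})$, and it has no nontrivial automorphism. We draw
three conclusions.

First, $Z^{ss}$ is empty for every chart of $M\setminus\{\pi(A)\}$. By Lemma
\ref{lem:local}, all the sheaves $\cH_{j,k}$ are supported at the point $\pi(A)$
for $k\gg0$.

Second, on any chart $Z^{ss}$ is a finite union of free orbits, one for each
point of $U$ over $\pi(A)$. So it has dimension $\dim G$ if it is nonempty. Since
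$\rk V^0-\rk V^1=\chi(v,v)=-\dim\fM$, we have
\[
\dim Y=\dim\fM+\dim G+\rk V^0=\dim G+\rk V^1 .
\]
Thus $Z^{ss}$ has codimension $\rk V^1$ in the smooth scheme $Y$, and the section
is regular along $Z^{ss}$. Hence $H_j$ vanishes on $Z^{ss}$ for $j>0$. By Lemma
\ref{lem:local}, $\cH_{j,k}=0$ for $j>0$ and $k\gg0$.

Third, take a chart around $\pi(A)$. By Lemma \ref{lem:git}, there is an
invariant section of some $L^{-k_0}$, with $k_0>0$, that is nonzero at
$(A,\mathrm{id})$. Its powers show that $\cH_{0,k}\neq0$ whenever $k_0$ divides
$k$.

For a large multiple $k$ of $k_0$, the number $e_k(A)$ is therefore the length of
a nonzero sheaf supported at a point. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:criterion}
A nonempty complete hereditary stack $\fM(v)$ is smooth and irreducible. Its good
moduli space is normal and irreducible.
\end{theorem}
\begin{proof}
Let $A,A'\in\fM(v)$, and let $\fM$ be the connected component containing $A$.
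Proposition \ref{prop:key} with $Q=Q'=0$ gives an injection $B\to A'$ with
$B\in\fM$. It is an isomorphism, because $\chi(T,-)$ vanishes on its cokernel. So
$\fM(v)$ is connected. Being smooth, it is irreducible. The last statement
follows from Proposition \ref{prop:recall}.
\end{proof}

\subsection{Torsion-Free Sheaves}
Let $(X,\cA)$, $H$ and $I$ be as in Lemma \ref{lem:window}, with $H$ an ample
Cartier divisor. By that lemma the stack $\fW_I(v)$ is smooth. Let $E$ have
slopes in $I$, and let $0=E_0\subset E_1\subset\dots\subset E_n=E$ be its HN
filtration. All the modules $E_j/E_i$ with $i<j$ have slopes in $I$. We call $E$
\emph{tight} if $\Ext^1(E_i,E/E_i)=0$ for all $i$. The following observation is
standard; compare \cite{DLP}.

\begin{lemma}\label{lem:tight}
Each connected component of $\fW_I(v)$ contains a tight module. If $E$ is tight,
then so is $E/E_1$.
\end{lemma}
\begin{proof}
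Take a smooth morphism from a variety $S$ to the component. Shrink $S$ so that
the HN filtrations form a flat family. Let $E$ be the module at $u\in S$.
Consider the maps
\[
T_uS\longrightarrow\Ext^1(E,E)\longrightarrow\Ext^1(E_i,E/E_i).
\]
The first is surjective by smoothness. The second is surjective because
$\Ext^2(E,E_i)$ and $\Ext^2(E/E_i,E/E_i)$ vanish. The composite is zero because
$E_i$ deforms along with $E$. So $E$ is tight.

For $i\geq1$ we have $\Hom(E_1,E/E_i)=0$. Hence $\Ext^1(E_i/E_1,E/E_i)$ injects
into $\Ext^1(E_i,E/E_i)$, which proves the second statement.
\end{proof}

\begin{proposition}\label{prop:HN}
Let $E$ and $E'$ be tight modules of the same class, with slopes in $I$. Then
their HN filtrations have the same length, and corresponding factors have the
same class.
\end{proposition}
\begin{proof}
Let $p$ and $p'$ be the reduced Hilbert polynomials of $E_1$ and $E'_1$. By
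symmetry we may assume that $p\geq p'$, and that $\rk E_1\geq\rk E'_1$ if $p=p'$.
Take $\cP=\cP(p)$, $A=E_1$ and $Q=E/E_1$. The stack $\fM([A])$ is complete. Its
objects have slopes in $I$, so it is hereditary. Let $\fM$ be the connected
component containing $A$.

For $B\in\fM$ we have $\Hom(B,Q)=0$ by semistability, and $\Ext^{\geq2}(B,Q)=0$
by Lemma \ref{lem:window}. As $E$ is tight, $\chi(B,Q)=\chi(A,Q)=0$. So all the
groups $\Ext^i(B,Q)$ vanish.

Put $A'=0$ if $p>p'$, and $A'=E'_1$ if $p=p'$. Let $Q'=E'/A'$. The HN factors of
$Q'$ have reduced Hilbert polynomials less than $p$. Together with Lemma
\ref{lem:window}, this gives (\ref{eq:F}). By Proposition \ref{prop:key}, some
$B\in\fM$ is a submodule of $A'$. So $A'\neq0$ and $p=p'$. The quotient $A'/B$
lies in $\cP(p)$, and it has rank zero by our assumption on the ranks. Hence it
is zero, and $[E_1']=[E_1]$.

The modules $E/E_1$ and $E'/E_1'$ are both zero, or they are tight of the same
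class. We conclude by induction on the rank.
\end{proof}

\begin{theorem}\label{thm:sheaves}
Let $(X,\cA)$ be a regular order on a surface. Let $H$ be a nef real Cartier
class with $K\cdot H<0$, and let $I$ be a half-open interval of length
$-K\cdot H$. Fix a class $v$ of positive rank.
\begin{enumerate}
\item If $H$ is an ample Cartier divisor, then $\fW_I(v)$ is smooth and
irreducible, or empty.
\item In general, all torsion-free modules of class $v$ with slopes in $I$ are
smooth points of one irreducible component of the stack of coherent modules.
\end{enumerate}
\end{theorem}
\begin{proof}
1. We must show that the smooth stack $\fW_I(v)$ is connected. By Lemma
\ref{lem:tight}, it suffices to connect two tight modules $E$ and $E'$. By
scaling extension classes, each of them degenerates inside $\fW_I(v)$ to the sum
of its HN factors. By Proposition \ref{prop:HN}, the factors have the same
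classes $v_1,\dots,v_n$. So both sums lie in the image of the direct sum map
\[
\fM(v_1)\times\dots\times\fM(v_n)\longrightarrow\fW_I(v).
\]
The source is connected by Theorem \ref{thm:criterion}.

2. Let $E$ and $E'$ be two such modules. Then
\begin{equation}\label{eq:spread}
\max\{\mu^+_H(E),\mu^+_H(E')\}-\min\{\mu^-_H(E),\mu^-_H(E')\}<-K\cdot H .
\end{equation}
Choose ample divisors $D_1,\dots,D_m$ that span the space of numerical Cartier
classes. There are arbitrarily small $\epsilon_i>0$ for which the ample class
$H'=H+\sum\epsilon_iD_i$ is rational. From the definitions,
\[
\mu^+_{H'}\leq\mu^+_H+\sum\epsilon_i\mu^+_{D_i},\qquad
\mu^-_{H'}\geq\mu^-_H+\sum\epsilon_i\mu^-_{D_i}.
\]
So (\ref{eq:spread}) holds for $H'$ when the $\epsilon_i$ are small. Apply 1 to
an integral multiple of $H'$ and a suitable interval. It shows that $E$ and $E'$
lie in a common smooth irreducible open substack.
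\end{proof}

\begin{corollary}\label{cor:sheaves}
Let $H$ be an ample Cartier divisor with $K\cdot H<0$, and let $v$ have positive
rank. The stack of $\mu_H$-semistable torsion-free modules of class $v$ is smooth
and irreducible, or empty. The space $M_H(v)$ is a normal irreducible projective
variety, or empty.
\end{corollary}
\begin{proof}
Choose $I$ containing $\mu_H(v)$. The stacks of slope semistable and of Gieseker
semistable modules are open in $\fW_I(v)$. For $M_H(v)$, use Proposition
\ref{prop:recall}.
\end{proof}

\subsection{Bridgeland Semistable Objects}
\begin{theorem}\label{thm:bridgeland}
Let $X$ be a smooth projective surface with $-K_X$ nef and numerically nonzero.
Let $\sigma=\sigma_{\beta,\omega}$ and $\im Z_\sigma(v)>0$. Assume that every
stable factor $F$ of every object of $\fM_\sigma(v)$ satisfies
\begin{equation}\label{eq:factor}
(\rk F,K_X\cdot c_1(F))\neq(0,0).
\end{equation}
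Then $\fM_\sigma(v)$ is smooth and irreducible, or empty. The assumption holds in
both cases of Theorem \ref{intro:bridgeland}.
\end{theorem}
\begin{proof}
The objects of $\fM_\sigma(v)$ lie in $\cP_\ell$ for some $\ell=(\alpha,\rho)$.
Proposition \ref{prop:ext2}, applied to their stable factors, shows that
$\fM_\sigma(v)$ is hereditary. It is complete, so Theorem \ref{thm:criterion}
applies.

Suppose that $X$ is del Pezzo, and let $F\in\cP_\ell$ be nonzero of rank zero.
Put $h=-K_X/\sqrt{K_X^2}$. By Lemma \ref{lem:constant}, $F$ has phase $\frac12$
for $\sigma_{-\alpha,\rho h}$. So $h\cdot c_1(F)>0$, and (\ref{eq:factor}) holds.
If instead $\sigma$ is generic for $v$, the stable factors have classes in
$\mathbb Q_{>0}v$. They inherit (\ref{eq:factor}) from $v$.
\end{proof}

\begin{corollary}
Let $X$ be a del Pezzo surface, $\sigma=\sigma_{\beta,\omega}$ and
$\im Z_\sigma(v)>0$. Let $\sigma_+$ and $\sigma_-$ lie in chambers for $v$ whose
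closures contain $\sigma$. If the moduli spaces of $\sigma_+$-stable and of
$\sigma_-$-stable objects of class $v$ are both nonempty, then they are
birational.
\end{corollary}
\begin{proof}
The two stacks of stable objects are nonempty open substacks of the irreducible
stack $\fM_\sigma(v)$. So they share a dense open substack.
\end{proof}

\section{Examples}
\subsection{Applications}
\begin{example}
On a del Pezzo surface every polarization satisfies $K_X\cdot H<0$. So Corollary
\ref{cor:sheaves} applies to all $H$ and all $v$ of positive rank. For $H=-K_X$
and any ruling we have $(K_X+f)\cdot H=2-K_X^2$. Thus degrees $1$ and $2$ lie
outside Walter's range.

Next let $X$ be the blowup of $\mathbf P^2$ at $n$ distinct points, with line
class $l$ and exceptional curves $E_i$. Suppose that $H=tl-\sum E_i$ is an ample
rational class. For the ruling $f=l-E_1$, Walter's condition reads $t>(n-1)/2$.
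Corollary \ref{cor:sheaves} applies as soon as $t>n/3$.
\end{example}

\begin{example}
Terminal orders are maximal and have global dimension two \cite{CI}. So Corollary
\ref{cor:sheaves} applies, for every polarization, to each terminal order with
$-K$ ample.

Similarly, let $X$ have quotient singularities. Let $\mathcal V$ be a reflexive
sheaf whose completed stalk at each singular point contains every indecomposable
reflexive module as a summand. Then $\cA=\mathcal End(\mathcal V)$ is a regular
order with $K=K_X$, and its modules are the orbifold sheaves on $X$. Hence the
corollary also applies to orbifold sheaves on every log del Pezzo surface.
\end{example}

\begin{example}
Proposition \ref{prop:HN} gives a numerical test for emptiness. Let
$A_1,\dots,A_n$, with $n\geq2$, be semistable torsion-free modules with strictly
decreasing reduced Hilbert polynomials. Suppose that
\[
\mu_H(A_1)-\mu_H(A_n)<-K\cdot H,\qquad \chi(A_i,A_j)=0\ \text{ for }i<j .
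\]
Then $\bigoplus A_i$ is tight, with $n$ HN factors. A semistable module of the
same class would be tight, with one factor. So $M_H(\sum[A_i])$ is empty.
\end{example}

\subsection{Sharpness of the Hypotheses}\label{sec:sharp}
\begin{example}
The interval in Theorem \ref{thm:sheaves} cannot be closed. On $\mathbf P^2$ take
$I=[-3,0]$, rank two, $c_1=-3$ and $c_2=1$. By the Bogomolov inequality, every
such sheaf is slope unstable. The only possible pairs of HN factors with slopes
in $I$ are
\[
(\cO,\ \mathcal I_x(-3))\qquad\text{and}\qquad(\mathcal I_x,\ \cO(-3)),
\]
where $x$ is a point. For each pair $(A,Q)$ the stacks of the two factors have
dimensions adding up to $0$. Also $\Ext^2(Q,A)=0$ and $\chi(Q,A)=9$. So
$\fW_I(v)$ is the union of two disjoint irreducible strata, both of dimension
$-9$. It is therefore reducible.
\end{example}

\begin{example}
The inequality $K_X\cdot H<0$ cannot be weakened to $K_X\cdot H\leq0$. Take a K3
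surface with an ample divisor $H$ and a divisor $D$ such that $H\cdot D=0$ and
$D^2=-6$. Then $h^1(\cO(\pm D))=1$. The nonsplit extensions of $\cO(D)$ by $\cO$
and of $\cO$ by $\cO(D)$ are $\mu_H$-semistable and simple, with $\chi(E,E)=2$.
So they are rigid. Only the first has a section. They are thus distinct open
points of the stack of slope semistable sheaves.

For rational surfaces, \cite[Theorem 1.1]{CH} gives a polarization with
$K_X\cdot H>0$ on the blowup of $\mathbf P^2$ at $25$ very general points, for
which one space $M_H(v)$ is a disjoint union of $25$ copies of $\mathbf P^8$.
\end{example}

\begin{example}
Condition (\ref{eq:factor}) cannot be dropped. Let $C_1$ and $C_2$ be
$(-2)$-curves on a weak del Pezzo surface with $C_1\cdot C_2=1$. For $t\gg0$ the
sheaves $\cO_{C_i}(-1)$ are semistable of phase $\frac12$ for
$\sigma_{0,t\omega}$. Their two nonsplit extensions are the line bundles on
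$C_1\cup C_2$ of bidegrees $(0,-1)$ and $(-1,0)$. These are rigid and have the
same class. Hence the stack of semistable objects of this class is reducible.
\end{example}

\end{document}
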